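# The sharp range of the square function estimate for the moment curve over non-archimedean fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hickman and Wright proved a square function estimate for the moment curve over non-archimedean local fields, for even exponents $p\le 2n$. We prove it for all real $2\le p<\frac{n(n+1)}2+1$, with a constant independent of the scale. For $n\ge3$ this range is exact. The same proof gives decoupling and Vinogradov's mean value theorem with no $\varepsilon$-loss below the critical exponent.

## 1. Introduction

Let $\mathbb K$ be a non-archimedean local field with ring of integers $\mathfrak o$, uniformiser $\pi$ and residue field of order $q=|\pi|^{-1}$. Let $e$ be a character that is trivial on $\mathfrak o$ but not on $\pi^{-1}\mathfrak o$. As in [HW], $n\ge2$ and the residue characteristic exceeds $n$. Put
$$\gamma(t)=(t,\dots,t^n),\qquad p_n=\tfrac{n(n+1)}2+1,\qquad E_Ig(x)=\int_Ie(x\cdot\gamma(t))g(t)\,dt .$$
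A ball $I\subset\mathfrak o$ of radius $q^{-h}$ has *depth* $h(I)=h$. Fix $\delta=q^{-N}$ and let $\theta$ run over the balls of depth $N$. Let $C_p(N)$ be the best constant in
$$\|E_{\mathfrak o}g\|_{L^p(B)}\le C_p(N)\Big\|\Big(\sum_\theta|E_\theta g|^2\Big)^{1/2}\Big\|_{L^p(B)},$$
where $B\subset\mathbb K^n$ is any ball of radius $\delta^{-n}$.

**Previous results.** Hickman and Wright [HW] proved $C_{2m}(N)\le(m!)^{1/2m}$ for $m\le n$. Hughes [H] gave another proof at exponent $2n$, for more general fields. Over $\mathbb R$, the uniform estimate for even $p\le 2n$ is in [GGPRY]. Maldague [M] for $n=3$, and Guth and Maldague [GM] in general, reached $p\le p_n$ over $\mathbb R$ with a loss $\delta^{-\varepsilon}$. The refinement of Jeong and Oh [JO] has the same loss.

Decoupling for $p\le n(n+1)$, and its discrete form, are known with an $\varepsilon$-loss [BDG, W, JL]. For the parabola that loss has recently been removed or made sharp [DFGGL, LY, P].

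**New results.** Implicit constants may depend on $\mathbb K$, $n$ and the exponents, but never on $N$.

**Theorem 1.**

(a) If $2\le p<p_n$, then $\sup_NC_p(N)<\infty$.

(b) $C_{p_n}(N)\lesssim_\varepsilon\delta^{-\varepsilon}$. If $n\ge3$, then $C_{p_n}(N)\gtrsim N^{1/p_n}$.

(c) If $p>p_n$, then $C_p(N)$ grows at least like a power of $1/\delta$.

Part (a) follows from a stronger statement. For $t\in I$ put
$$T_I=\{y:\ |y\cdot\gamma^{(j)}(t)|\le q^{jh(I)},\ 1\le j\le n\}.$$
Call $F$ *adapted to $I$* if $F(x+y)=e(y\cdot\gamma(t))F(x)$ for all $y\in T_I$. Neither definition depends on $t$. Adaptedness says that $\widehat F$ is supported in the usual anisotropic box around $\gamma(I)$. A function adapted to $I$ is adapted to every larger ball.

**Theorem 2.** Let $2<p\le P$ and $p+P<2p_n$. If $f_\theta$ is adapted to $\theta$, $f=\sum f_\theta$ and $S^2=\sum|f_\theta|^2$, then
$$\int_{S>0}|f|^PS^{p-P}\lesssim\int S^p .$$

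**Corollary 3.** Let $2\le P<n(n+1)$. Then $\|f\|_P\lesssim(\sum\|f_\theta\|_P^2)^{1/2}$. Also, for finitely supported $(a_m)$,
$$\Big\|\sum_{m\in\mathbb Z}a_me^{2\pi i(mx_1+\dots+m^nx_n)}\Big\|_{L^P([0,1]^n)}\lesssim\|a\|_{\ell^2}.$$
In particular, if $s<n(n+1)/2$, the Vinogradov system of degree $n$ in $2s$ variables has $O(|A|^s)$ solutions in any finite set $A\subset\mathbb Z$.

**Method.** We use a martingale form of the high-low method [GMW]; stopping times of this kind also appear in [DFGGL, LY]. The induction alternates between curves and cones, as in [M, GM]. It uses the Pramanik–Seeger iteration [PS], refined decoupling in the sense of [GIOW], and the broad–narrow dichotomy [BG]. The main new ingredients are Proposition 11, whose loss depends only on the number of sectors, and the removal of that loss in Section 4.

We quote only classical tools: real interpolation and the martingale inequalities of Doob and Burkholder in $L^r$, $1<r<\infty$. These include the $\ell^s$-valued Doob inequality for $1<s<\infty$, and the unconditionality of two-parameter martingale differences on a product space.

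## 2. Cone martingales

Put $d=n-1$. Identify $x\in\mathbb K^n$ with the polynomial $u(z)=x\cdot\gamma'(z)$, of degree at most $d$. For $t\in I$ and $u=\sum c_j(z-t)^j$ let
$$\|u\|_I=\max_j|c_j|q^{-jh(I)},\qquad G_{I,k}=\{u:\|u\|_I\le q^k\}.$$
This norm is multiplicative and independent of $t$, and $T_I=G_{I,h(I)}$. For $J\subset I$,
$$G_{I,k}\subset G_{J,k}\subset G_{I,\,k+d(h(J)-h(I))}.\tag{1}$$

Write $\hat J$ for the parent of $J$. Let $\mathbb E_k$ be the average over translations by constant polynomials $c$ with $|c|\le q^k$; these are translations in $x_1$. Put $|F|_k=(\mathbb E_k|F|^2)^{1/2}$. If $F,F'$ are adapted to disjoint balls at distance $q^{-b}$, averaging over $|c|\le q^{b+1}$ gives
$$\mathbb E_k(F\overline{F'})=0\qquad(k>b).\tag{2}$$

A *cone martingale over $I$* is a sequence of functions $X_k\ge0$ such that $X_k$ is $G_{I,k}$-invariant, $\mathbb E_{k+1}X_k=X_{k+1}$, and $X_k$ is independent of $k$ for all sufficiently negative $k$. Larger $k$ means earlier time. It is *standard* if it equals a constant, its *initial value*, both for large $k$ and outside a compact set. Write
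$$\Delta_k=X_k-X_{k+1},\qquad X_k^*=\sup_{j\ge k}X_j,\qquad X^*=\sup_kX_k .$$
The *passage time over $\lambda$* is the largest $k$ with $X_k>\lambda$, or $-\infty$ if there is none. Since $X_{k+1}$ is an average of $q$ translates of $X_k$, we have $X_k\le qX_{k+1}$. A cone martingale stopped at one of its passage times is again a cone martingale.

**Lemma 4.** Let $v$ be a product of at most $d$ factors $z-t_i$ with $t_i\in\mathfrak o\setminus J$, and let $\|v\|_J=q^{-b}$. If $Y$ is $G_{J,k}$-invariant, its average over $\{cv:|c|\le q^{k+1+b}\}$ is $\mathbb E_{k+1}Y$. Hence a cone martingale over $J$ is also a martingale for the averages over the groups $\{cv:|c|\le q^{k+b}\}$.

*Proof.* For $t\in J$ we have $|v(t)|=q^{-b}$ and $\|v-v(t)\|_J\le q^{-b-1}$. So $cv-cv(t)\in G_{J,k}$. ∎

**Lemma 5.** If $X$ is standard and $s$ is a stopping time for $(\mathbb E_k)$ with $\{s>-\infty\}$ bounded, then
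$$\sum_k\int1[s>k]\,1[X_{k+1}\le a]\,\Delta_k^2\le2qa\int_{s>-\infty}X_s .$$

*Proof.* Let $\phi$ be the $C^1$ function equal to $y^2$ on $[0,qa]$ and affine afterwards. Then $0\le\phi(y)\le2qay$, and
$$\mathbb E_{k+1}\phi(X_k)-\phi(X_{k+1})\ge1[X_{k+1}\le a]\,\mathbb E_{k+1}\Delta_k^2 .$$
Sum over $k<s$ and integrate. ∎

**Lemma 6.** Fix $t_0\in\mathfrak o$ and $1<r<\infty$. Let $J$ run over finitely many balls with $t_0\in\hat J\setminus J$. Let $Y_J=\sum_k\chi_{J,k}\Delta_{J,k}$ be a compactly supported finite sum, where $\Delta_{J,k}$ are the increments of a cone martingale over $J$ and $\chi_{J,k}$ is $G_{\hat J,k+1}$-invariant. If $Y_J\ge-b_J$ with $b_J\ge0$, then
$$\Big\|\sum Y_J\Big\|_r^r\lesssim\Big\|\sum b_J\Big\|_r^r+\sum\|Y_J\|_r^r .$$

*Proof.* Use coordinates $u=c_0+c_1(z-t_0)+\cdots$. By Lemma 4, $\chi_{J,k}\Delta_{J,k}$ is a two-parameter martingale difference in $(c_0,c_1)$, of index $(k,k+h(\hat J))$. There are fewer than $q$ balls $J$ of each depth. Unconditionality and Khintchine's inequality give
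$$\Big\|\sum Y_J\Big\|_r\lesssim\Big\|\Big(\sum Y_J^2\Big)^{1/2}\Big\|_r\le\Big\|\sum|Y_J|\Big\|_r^{1/2}\big\|\max|Y_J|\big\|_r^{1/2}.$$
Now use $\sum|Y_J|\le\sum Y_J+2\sum b_J$ and rearrange. ∎

For a standard $X_J$, and $\lambda$ above its initial value, define the *burst set*
$$\mathcal B_J(\lambda,\rho,\ell)=\{x:\ X_{J,k}>\lambda\text{ and }X^*_{J,k+\ell}\le\rho\lambda\text{ for some }k\}.$$

**Lemma 7.** Let $J_1,J_2$ be disjoint balls at distance $q^{-b}$, and let $1\le\ell_i\le h(J_i)-b$. Then $\mathcal B_i=\mathcal B_{J_i}(\lambda,\rho,\ell_i)$ satisfy
$$|\mathcal B_1\cap\mathcal B_2|\le\rho(|\mathcal B_1|+|\mathcal B_2|).$$

*Proof.* On $\mathcal B_i$, the passage time $k_i$ of $X_{J_i}$ over $\lambda$ is an admissible $k$. By symmetry it suffices to treat the part where $k_1+\ell_1\ge k_2+\ell_2$.

Take $t\in J_1$ and put $H_j=\{c(z-t):|c|\le q^{j+b}\}$. The set $\mathcal B_1\cap\{k_1=k\}$ is invariant under $G_{J_1,k}\supset H_{k+\ell_1}$. By Lemma 4, $X_{J_2}$ is a martingale for $(H_j)$. On the relevant cosets of $H_{k+\ell_1}$ it starts from at most $\rho\lambda$, so it exceeds $\lambda$ on a proportion at most $\rho$ of each. Sum over $k$. ∎

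**Lemma 8.** Let $I_1,\dots,I_n$ be disjoint balls, and let $\tau$ run over finitely many disjoint balls inside them. Let $Z_\tau$ be a standard cone martingale over $\tau$, with $Z_{\tau,k}$ independent of $k\le h(\tau)$. Let $g_\tau$ be adapted to $\tau$, with $a/2<|g_\tau|^2\le Z_{\tau,h(\tau)}$ wherever $g_\tau\neq0$.

Put $\zeta=\alpha\sqrt a/4$, and suppose that each $Z_i=\sum_{\tau\subset I_i}Z_\tau$ has initial value at most $\zeta$. Let $U$ be the set where
$$\sup_k\Big|\sum_{\tau\subset I_i,\ h(\tau)\ge k}g_\tau\Big|_k>\alpha\quad\text{for every }i.$$
Then $|U|\lesssim(\sqrt a/\alpha)^n\sum_i|\{Z_i^*>\zeta\}|$.

*Proof.* Let $s_i$ be the passage time of $Z_i$ over $\zeta$. Sums below are over $\tau\subset I_i$. Put
$$Y_{i,k}=\Big|\sum_{h(\tau)\ge k}g_\tau1[s_i\ge h(\tau)]\Big|_k^2+\sum_{h(\tau)<k}Z_{\tau,k}.$$
By (2), the first term equals $\sum_J|\sum_{\tau\subset J}g_\tau1[s_i\ge h(\tau)]|^2$, summed over $J\subset I_i$ of depth $\max(k,h(I_i))$. Hence $Y_{i,k}$ is $G_{I_i,k}$-invariant. A ball $\tau$ of depth $k$ is one of these $J$ and satisfies $|g_\tau|^2\le Z_{\tau,k}$. So $\mathbb E_{k+1}Y_{i,k}\le Y_{i,k+1}$.

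For $k>s_i$ we have $Y_{i,k}\le\zeta$, so $Y_{i,k}\le q\zeta$ for $k\ge s_i$. Also
$$\sum_{h(\tau)>s_i}|g_\tau|\le\zeta\sqrt{2/a}\le\alpha/2.$$
Thus on $U$ each $s_i$ is finite and $\sup_kY_{i,k}>\alpha^2/4$. Stop $Y_i$ when it first exceeds $\alpha^2/4$.

Choose $t_i\in I_i$, put $v_i=\prod_{j\ne i}(z-t_j)$, and write $\|v_i\|_{I_i}=q^{-b_i}$. Then $\|v_i\|_{I_j}\le q^{-b_j-1}$ for $j\ne i$. So averaging over $\{cv_i:|c|\le q^{m+1}\}$ fixes $Y_{j,m-b_j}$ for $j\ne i$. By Lemma 4 it acts on $Y_{i,m-b_i}$ as $\mathbb E_{m+1-b_i}$. Therefore $\prod_iY_{i,m-b_i}$ is a supermartingale for the groups $\{\sum c_iv_i:|c_i|\le q^m\}$.

At the stopping time $m^*=\max_i(s_i+b_i)$ this product is at most $(q\zeta)^n$. On $U$ it ends above $(\alpha^2/4)^n$. Hence $(\alpha^2/4)^n|U|\le(q\zeta)^n|\{m^*>-\infty\}|$. ∎

## 3. An inequality for sums of cone martingales

We prove Theorem 2 by induction on $n$. If $n\ge3$, assume it in dimension $d$. If $n=2$, nothing is assumed, and $p_1=2$.

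The function $\Phi(V,w)=V(V/w)^{p_d-2}$ is convex and homogeneous of degree one, hence subadditive. Set $\Phi(0,0)=0$.

**Lemma 9.** Let $\ell\ge1$. Let $\sigma$ run over $m$ balls in $I$, of one common depth at most $h(I)+b\ell$. Let $F_\sigma$ be compactly supported and $G_{\sigma,k}$-invariant, with $\mathbb E_{k+1}F_\sigma=0$. Then
$$\int\Phi\Big(\mathbb E_{k+\ell}\Big|\sum F_\sigma\Big|^2,\ \mathbb E_{k+\ell}\sum|F_\sigma|^2\Big)\lesssim_{b,\varepsilon}m^\varepsilon\sum\|F_\sigma\|_2^2 .$$

*Proof.* First work in $\mathbb K^d$, with the curve of degree $d$. Let $g_J$ be adapted to at most $m$ balls $J$ of equal depth. Let $w_J\ge0$ be $T_J$-invariant and positive where $g_J\neq0$. We claim that
$$\int\Phi\Big(\Big|\sum g_J\Big|^2,\sum w_J\Big)\lesssim_\varepsilon m^\varepsilon\sum\int\Phi(|g_J|^2,w_J).\tag{3}$$

For $d=1$ this is orthogonality. Let $d\ge2$. At each point, discard the terms with $|g_J|\le m^{-1}\max|g_{J'}|$ or $w_J\le m^{-C}\sum w_{J'}$. For large $C$ they contribute $O(\sum\Phi(|g_J|^2,w_J))$. The others fall into $O(\log^22m)$ dyadic classes of $(|g_J|,w_J)$.

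Restriction to a class preserves adaptedness, and the right side of (3) is additive over classes. So we may assume that $|g_J|\sim w_J\sim1$ or both vanish. Let $\nu\le m$ count the nonzero terms. Theorem 2 with $p=2+\varepsilon$ and $P=2p_d-2-2\varepsilon$ gives
$$\int\Big|\sum g_J\Big|^{2p_d-2}\nu^{2-p_d}\lesssim m^{3\varepsilon}\int\nu .$$
This proves (3).

For the lemma, dilate so that $k=0$. Assume $\ell\ge d$, since otherwise $m\lesssim_b1$. Decompose $F_\sigma=\sum_\xi F^\xi_\sigma$, where $F_\sigma^\xi(u+c)=e(\xi c)F_\sigma^\xi(u)$ for constants $|c|\le q^\ell$. Only $|\xi|=1$ occurs. Since $\mathbb E_\ell|F|^2=\sum_\xi|F^\xi|^2$, subadditivity reduces us to a single $\xi$. A dilation makes $\xi=1$.

Put $F_J=\sum_{\sigma\subset J}F_\sigma$ and $w_J=\sum_{\sigma\subset J}|F_\sigma|^2$. For $t\in J$,
$$F_J(u+y)=e(y(t))F_J(u)\quad\text{if }\|y-y(t)\|_J\le1\text{ and }|y(t)|\le q^\ell,$$
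and $w_J$ is invariant under such $y$.

Take an intermediate ball and rescale it to $\mathfrak o$ by an affine change of $z$. Consider its subballs $J$ of a depth $j\le\ell/d$. Restrict to any translate of $\{y=y_1z+\dots+y_dz^d\}\cong\mathbb K^d$. There the group $T_J$ of the degree $d$ curve is $\{\|y-y(t)\|_J\le1\}$, and its elements satisfy $|y(t)|\le q^{jd}\le q^\ell$. So (3) applies to $F_J$ and $w_J$.

Integrate over the translates. After $O_b(1)$ such steps we have passed from $I$ to the balls $\sigma$. ∎

The next lemma says that slow growth is rare. Write $\mu_\sigma(\lambda)=|\{X_\sigma^*>\lambda\}|$.

**Lemma 10.** Let $X=\sum X_\sigma$, where the $X_\sigma$ are standard cone martingales over $m$ disjoint balls $\sigma\subset I$. Let $\ell_\sigma\ge1$ be integers and $0<\rho,\kappa<1$. Suppose the initial values are at most $\rho\kappa\lambda/(8qm)$. Put $W_k=\sum X^*_{\sigma,k}$, and let $s$ be its passage time over $\rho\lambda$.

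In each case below there is a set $\mathcal E_\lambda$ such that every point of $\{X^*>\lambda\}\setminus\mathcal E_\lambda$ has a time $k$ with
$$\sum_\sigma X_{\sigma,k_\sigma}>\lambda/2,\qquad k_\sigma=\max(k,s+1-\ell_\sigma).\tag{4}$$

(a) If $h(\sigma)\le h(I)+\ell_\sigma$ for all $\sigma$, then
$$|\mathcal E_\lambda|\lesssim\kappa|\{W^*>\rho\lambda\}|+\sum_\sigma\mu_\sigma(\kappa\lambda).$$

(b) If all $\ell_\sigma=\ell$, and the $\sigma$ have a common depth at most $h(I)+b\ell$, then
$$|\mathcal E_\lambda|\lesssim_{b,\varepsilon}m^\varepsilon\Big(\kappa|\{W^*>\rho\lambda\}|+\kappa^{-p_d}\sum_{\sigma,a}(a/\lambda)^{p_d}\mu_\sigma(a)\Big),$$
where $a$ runs over the numbers $2^{-i}\lambda$ in $[\lambda/8qm,\lambda]$.

*Proof.* The difference $X_k-\sum X_{\sigma,k_\sigma}$ equals
$$\sum_{j\ge k}\sum_\sigma1[s\ge j+\ell_\sigma]\,\Delta_{\sigma,j}.\tag{5}$$
We bound it by $\lambda/2$ at the passage time $k$ of $X$ over $\lambda$. Note that $X_s\le q\lambda$.

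(a) Insert the factors $1[X^*_{\sigma,j+1}\le\kappa\lambda]$ into (5). This changes nothing outside $\bigcup\{X_\sigma^*>\kappa\lambda\}$.

The resulting terms are orthogonal. This is clear for different $j$. For equal $j$ and balls $\sigma\ne\sigma'$ at distance $q^{-i}$, take $t\in\sigma'$ and average over $\{c(z-t):|c|\le q^{j+1+i}\}$. This group lies in $G_{\sigma',j}$, in $G_{\sigma,j+1}$ and in $G_{I,j+\min(\ell_\sigma,\ell_{\sigma'})}$. So it fixes all the indicators and $\Delta_{\sigma',j}$. By Lemma 4, $\Delta_{\sigma,j}$ averages to zero.

By Lemma 5, the full sum has squared $L^2$ norm $\lesssim\kappa\lambda^2|\{W^*>\rho\lambda\}|$. Apply Doob's inequality.

(b) Let $a_0$ be the largest number $2^{-i}\lambda\le\lambda/4qm$. The terms of (5) with $X^*_{\sigma,j+1}\le a_0$ telescope, and contribute at most $qma_0\le\lambda/4$. For $a_0\le a<\lambda$ put
$$F_{\sigma,j}=1[a<X^*_{\sigma,j+1}\le2a]\,\Delta_{\sigma,j},\qquad V_j=\mathbb E_{j+\ell}\Big|\sum_\sigma F_{\sigma,j}\Big|^2,\qquad v_j=\mathbb E_{j+\ell}\sum_\sigma F_{\sigma,j}^2 .$$
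The corresponding part of (5) is a martingale with squared $L^2$ norm $\sum_j\int1[s\ge j+\ell]V_j$. With $R=\kappa\lambda/a$,
$$V_j\le Rv_j+R^{2-p_d}\Phi(V_j,v_j).$$
By Lemma 5, the first term contributes $\lesssim\kappa\lambda^2|\{W^*>\rho\lambda\}|$. For the second, use Lemma 9, and then Lemma 5 with the passage time of $X_\sigma$ over $a$. This gives $\lesssim m^\varepsilon R^{2-p_d}a^2\sum\mu_\sigma(a)$. Apply Doob's inequality at height $c\lambda/\log2m$ for each $a$. ∎

**Proposition 11.** Let $r\ge p_d$ and $\varepsilon>0$. For each $M$ there is $\Gamma(M)$ with the following property. If $X$ is a sum of standard cone martingales $X_\tau$ over $M$ disjoint balls, with initial values at most $\beta$, where $\beta>0$, then
$$\int_{\Gamma(M)\beta}^\infty\lambda^{r-1}|\{X^*>\lambda\}|\,d\lambda\lesssim_\varepsilon M^{r-p_d+\varepsilon}\sum_\tau\int_\beta^\infty\lambda^{r-1}\mu_\tau(\lambda)\,d\lambda .$$

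*Proof.* Normalise $\beta=1$. Let $A(M)$ be the infimum of the constants that work for some $\Gamma(M)$. Trivially $A(M)\le M^r$. Put $\eta=\limsup\log A(M)/\log M$, and suppose for contradiction that $\eta>r-p_d$.

**Notation.** Call the balls $\tau$ *leaves*. Put $X_I=\sum_{\tau\subset I}X_\tau$, and let $\#I$ be the number of leaves in $I$. For a family of sets $\mathcal E_\lambda$ let
$$\mathcal T_\Gamma[\mathcal E]=\int_\Gamma^\infty\lambda^{r-1}|\mathcal E_\lambda|\,d\lambda .$$
Write $\mathcal T(I)$ for $\mathcal T[\{X_I^*>\lambda\}]$. The relation $\mathcal T[\mathcal E]\preceq\sum c_i\mathcal T[\mathcal E^i]$ means that for every $\Gamma'\ge M$ there is $\Gamma=\Gamma(\Gamma',M)$ with
$$\mathcal T_\Gamma[\mathcal E]\le M^{o(1)}\sum c_i\mathcal T_{\Gamma'}[\mathcal E^i].$$
The $o(1)$ is uniform in $\Gamma'$, the balls and the martingales. We compose only boundedly many such relations.

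In Lemma 10, we have $X_{\sigma,k}\le2\Gamma'+\mathbb E_k(X_{\sigma,-\infty}1[X^*>2\Gamma'])$. Hölder's inequality and the $\ell^{1+\varepsilon}$-valued Doob inequality therefore give $\mathcal T[\{W^*>\lambda\}]\preceq\mathcal T(I)$. Taking $\kappa=\rho^{r+1}$, we get
$$\mathcal T[\mathcal E]\preceq\rho\,\mathcal T(I)+\rho^{-r(r+1)}\,\Theta\sum_\sigma\mathcal T(\sigma),\tag{6}$$
where $\Theta=1$ in case (a) and $\Theta=m^{r-p_d}$ in case (b).

**Sorting the leaves.** We will choose large integers $L,L_1,L_2,L_3$, in this order and independently of $M$. Put $L_4=L_2+L_1(L_3+10)$ and $K=M^{1/(LL_4)}$.

For a leaf $\tau$, let $I_0=\mathfrak o$, and let $I_{j+1}$ be the largest ball containing $\tau$ with $\#I_{j+1}\le\#I_j/K$. Put
$$\ell_j=h(I_{j+1})-h(I_j),\qquad s_j=\ell_{j+1}+\dots+\ell_{j+L_1}.$$
Assign $\tau$ to the first applicable case, with the least possible $j$, and define a ball $I$.

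1. For some $j<L_4$, $\#I_{j+1}\le\#I_j/K^L$. Put $I=I_j$.
2. For some $1\le j\le L_4-2L_1$, $s_j\le\ell_j$. Put $I=I_{j-1}$ and $\sigma=I_{j+1+L_1}$.
3. For some $1\le j\le L_4-3L_1$, $s_j\le L_1L_2\ell_j$. Put $I=I_{j-1}$.
4. Otherwise, put $I=I_1$ and $\sigma=I_{L_2+1}$.

The balls $I_j$ exist until case 1 occurs or $j=L_4$.

In case 3, every $i\in[j,j+L_1]$ has some $i'\in(i,i+L_1]$ with $\ell_{i'}>\ell_i/L_1$, since case 2 fails. So some $i>j+L_1$ has $\ell_i\ge y:=\lceil\ell_j/L_1^{L_1+1}\rceil$. The integer $b=\lceil s_j/y\rceil$ is $O(1)$, and
$$s_j\le by\le h(\tau)-h(I_{j+1}).$$
In this case let $\sigma\supset\tau$ be the ball of depth $h(I_{j+1})+by$.

Sort the leaves by the case, by $j$ and $b$, and by the dyadic sizes of $\#I$ and $\#\sigma$. There are $M^{o(1)}$ classes, so we may keep just one. We retain the original counts $\#$, and from now on consider only balls containing retained leaves. The balls $I$ are disjoint and number $O(M/\#I)$. By the definition of $\eta$, it suffices to prove for each $I$ that
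$$\mathcal T(I)\preceq K^{-c}\Sigma,\qquad\Sigma:=(\#I)^\eta\sum_{\tau\subset I}\mathcal T(\tau),\tag{7}$$
with $c>0$ fixed. Indeed, (7) gives $A(M)\le M^{\eta+o(1)}K^{-c}$, a contradiction. The definition of $\eta$ also gives
$$\sum_J\mathcal T(J)\preceq R^{-\eta}\Sigma\quad\text{for disjoint }J\subset I\text{ with }\#J\le\#I/R.\tag{8}$$

**Case 1.** There are at most $K$ minimal balls $H\subset I$ with $\#H>\#I/K$. Pick a point $t_0$ in each. The parent of every $J=I_{j+1}$ contains one of these points. So the balls $J$ split into at most $2K$ groups, each either a singleton or as in Lemma 6.

By pigeonholing, choose $\lambda_0\in[\Gamma',\Gamma'\exp(M^r)]$ with
$$\lambda_0^r\sum\mu_J(\lambda_0)\le M^{-r}\sum\mathcal T_{\Gamma'}(J).$$
Let $Y_J$ be the total increment of $X_J$ after its passage time over $\lambda_0$. Then
$$Y_J\ge-q\lambda_01[X_J^*>\lambda_0],\qquad X_I^*\le qM\lambda_0+\sup_k\Big|\mathbb E_k\sum Y_J\Big| .$$
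Doob's inequality, Lemma 6 and (8) give
$$\mathcal T(I)\preceq K^r\sum\mathcal T(J)\preceq K^{r-L\eta}\Sigma .$$
Choose $L\ge(r+1)/\eta$.

The remaining cases use the following pigeonhole fact.

$(*)$ *Suppose a ball is split into at most $Q$ balls $J$, and each $J$ into at most $Q$ balls $J'$. If $\sum X_{J,k}>\lambda$, then either some $X_{J,k}>\lambda/2$, or two balls $J'$ in different $J$ have $X_{J',k}>\lambda/2Q^2$.*

To see this, take the largest $J'$ term, and then the largest one outside its $J$.

**Cases 2 and 3.** Use $(*)$ with $J=I_j$, $J'=I_{j+1}$ and $Q=K^L$, and put $\lambda'=\lambda/2Q^2$. Apply Lemma 10 inside each $J'$, at height $\lambda'$, with the pieces $\sigma$ and with $\ell_\sigma=\ell_j$. Use part (a) in case 2 and part (b) in case 3.

By (4), outside the exceptional set, $\{X_{J'}^*>\lambda'\}$ lies in $\mathcal B_{J'}(\lambda'/2,2\rho,\ell_j)$. Lemma 7 applies to two such sets coming from different $J$. Each $J'$ has $O(R)$ pieces, where $R\sim\#I/\#\sigma\ge K^{L_1}$. So (6) and (8) give
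$$\mathcal T(I)\preceq\Big(K^{-\eta}+Q^{2r+2}\big(\rho+\rho^{-r(r+1)}R^{r-p_d-\eta}\big)\Big)\Sigma .$$
Take $\rho=Q^{-2r-3}$. Since $\eta>r-p_d$, a large choice of $L_1$ gives (7).

**Case 4.** Put $\ell_\sigma=h(\sigma)-h(I)=\ell_1+\dots+\ell_{L_2}$. Every $1\le j\le L_4-3L_1$ has some $i\in(j,j+L_1]$ with $\ell_i>L_2\ell_j$. Iterate this, starting from the largest of $\ell_1,\dots,\ell_{L_2}$. It follows that consecutive *generations*
$$\sigma=I_{L_2+1}\supset I_{L_2+1+L_1}\supset I_{L_2+1+2L_1}\supset\cdots$$
differ in depth by at least $\ell_\sigma$, for $L_3+2$ generations. Each ball contains at most $Q=K^{LL_1}$ balls of the next generation.

Apply Lemma 10(a) in $I$, with the $m\le K^{LL_2}$ pieces $\sigma$ and with $\rho^{-r(r+1)}=K^{\eta L_2/2}$. Where (4) holds, some $\sigma$ satisfies
$$X_{\sigma,k_\sigma}>\frac\lambda{4m}+\frac{X^*_{\sigma,s+1}}{4\rho},$$
because the right sides sum to at most $\lambda/2$. That point lies in $\mathcal B_\sigma(\lambda',8\rho,\ell_\sigma)$ for some $\lambda'\in2^{\mathbb Z}\lambda$ with $\lambda'\ge\lambda/8m$. For $G\subset\sigma$ write $b_G(\rho')=\mathcal T[\mathcal B_G(\lambda,\rho',\ell_\sigma)]$. Then (6) and (8) give
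$$\mathcal T(I)\preceq\rho\,\mathcal T(I)+K^{-\eta L_2/2}\Sigma+m^r\sum_\sigma b_\sigma(8\rho).\tag{9}$$
The first term is $\preceq\rho\Sigma$ by (8).

Let $G$ belong to one generation, and let $J,J'$ run over the next two. By $(*)$ and Lemma 7,
$$b_G(\rho')\preceq\sum_Jb_J(2\rho')+Q^{2r+4}\rho'\sum_{J'}b_{J'}(2Q^2\rho').$$
Put $H=\lceil4r(r+1)(rL+1)/\eta\rceil$. Expand $b_\sigma(8\rho)$ until $L_3$ generations have passed or the second term has been used $H$ times. Throughout, $\rho'\lesssim Q^{2H}\rho$.

Choose $L_2$ so large that $Q^{2r+4+2H}\le\rho^{-1/2}$. Each use of the second term then gains a factor $O(\rho^{1/2})$. Finish with $b_G\le\mathcal T(G)$ and (8). The last term of (9) is then
$$\preceq K^{rLL_2}\big(K^{-\eta L_3}+\rho^{H/2}\big)\Sigma .$$
Here $\rho^{H/2}\le K^{-(rL+1)L_2}$. A large choice of $L_3$ gives (7). ∎

## 4. Proof of Theorem 2

Multiplying by the indicator of a large ball, we may assume compact support. The inequality for a given $P$ implies it for smaller $P$, so assume $P>p_n$. Put
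$$\vartheta=(P-p)/2,\qquad r=P-n .$$
Since $p_n=p_d+n\ge2n$ and $p+P<2p_n$, we have
$$r>P/2,\qquad 0<r-p_d=P-p_n<\vartheta.\tag{10}$$

For balls of depth at most $N$, and for $k\le N$, put
$$f_I=\sum_{\theta\subset I}f_\theta,\qquad w_I=\sum_{\theta\subset I}|f_\theta|^2,\qquad X_{I,k}=|f_I|_k^2 .$$
By (2), $X_{I,k}=\sum|f_J|^2$, summed over $J\subset I$ of depth $\max(k,h(I))$. So $(X_{I,k})_{k\le N}$ is a cone martingale over $I$, running from $w_I$ to $|f_I|^2$. In particular $w_I$ is $G_{I,N}$-invariant.

For $\omega\in2^{\mathbb Z}$, let $\Omega_\omega(x)$ be the set of maximal balls with $w_I(x)\le\omega$. Membership of $I$ is $G_{\hat I,N}$-invariant, where $\hat{\mathfrak o}$ is read as $\mathfrak o$. Define
$$\mathcal F=\sum_\omega\omega^{-\vartheta}\int\sum_{I\in\Omega_\omega}(X_I^*)^{P/2}.$$
This is finite because $X_I^*\le q^Nw_I$. The terms with $I=\mathfrak o$ dominate the left side of Theorem 2, up to a constant. So we must show $\mathcal F\lesssim\int S^p$.

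Parameters $K,K_i,M$ below are powers of 2. The *size* of a family $\mathcal E(\omega,\lambda)$ of sets of pairs $(x,I)$, with $I\in\Omega_\omega(x)$, is
$$\sum_\omega\omega^{-\vartheta}\int_0^\infty\lambda^{P/2}\sum_I|\{x:(x,I)\in\mathcal E(\omega,\lambda)\}|\,\frac{d\lambda}\lambda .$$
Call the family *$\eta$-small* if its size is at most $\eta\mathcal F+C\int S^p$. Here $C$ may depend on all the parameters, but not on $f$ or $N$. By Doob's inequality, $\mathcal F$ is at most a fixed multiple of the size of $\{|f_I|^2>\lambda\}$. It suffices to show that this family is $\eta$-small for every $\eta>0$.

We use two bounds repeatedly. Shifting $\omega$ and $\lambda$ gives
$$\operatorname{size}\{X_J^*>\lambda/\Gamma\text{ for some }J\in\Omega_{\omega/K},\ J\subset I\}\lesssim\Gamma^{P/2}K^{-\vartheta}\mathcal F.\tag{11}$$
Next, let $\nu_\omega(x)$ be the largest number of disjoint balls with $w_J(x)>\omega/K$. Then $\nu_\omega\le KS^2/\omega$, and $\nu_\omega=0$ for $\omega\ge KS^2$. Since $P/2-\vartheta=p/2>1$,
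$$\sum_\omega\omega^{P/2-\vartheta}\nu_\omega\lesssim_KS^p.\tag{12}$$

Put $D=\lceil(P+1)/\vartheta\rceil$. For $I\in\Omega_\omega(x)$ let
$$\mathcal S_K(I)=\{J\in\Omega_{\omega/K}(x):\ J\subset I,\ w_J>\omega/K^D\},\qquad e_I=f_I-\sum_{J\in\mathcal S_K(I)}f_J .$$
The set $\mathcal S_K(I)$ has at most $K^D$ elements. It is unchanged by the translations in $\mathbb E_N$.

**Lemma 12.**
$$\sum_\omega\omega^{-\vartheta}\int\sum_{I\in\Omega_\omega}\sup_{k\le N}|e_I|_k^P\le CK^{-1}\mathcal F+C_K\int S^p .$$

*Proof.* By Doob's inequality we may replace the supremum by $|e_I|^P$. Call $J$ *heavy* if $w_J>\omega/K$, and *tiny* if $w_J\le\omega/K^D$. If $I$ is not heavy, then either $e_I=0$, or $e_I=f_I$ and $I\in\Omega_{\omega/K^D}$. These terms contribute at most $K^{-D\vartheta}\mathcal F$.

If $I$ is heavy, $e_I$ consists of the heavy $\theta\subset I$ and the tiny children of heavy balls in $I$. The heavy $\theta$ contribute at most $\sqrt{K\omega}$ pointwise, and (12) applies.

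For each ball $H$ fix $t_0\in H$. For $J$ with $\hat J\supset H$ put
$$\chi_J=1[H\text{ is a minimal heavy ball}]\;1[w_{\hat J}\le\omega]\;1[J\text{ is tiny}].$$
This function is $G_{\hat J,N}$-invariant. The heavy balls in $I$ split into at most $K$ paths, each going up from a minimal heavy ball. So the tiny part of $e_I$ is a sum of at most $K$ expressions $\sum_{h(\hat J)\ge h}\chi_Jf_J$, one for each such $H$.

Set aside the one child of $H$ containing $t_0$, which can be estimated separately. After multiplication by $e(-x_1t_0)$, the other terms are martingale differences for $(\mathbb E_k)$, indexed by $h(\hat J)$. Apply Burkholder's inequality. Then apply Lemma 6 with exponent $P/2$, $Y_J=\chi_J(|f_J|^2-w_J)$ and $b_J=\chi_Jw_J$. Since $\sum b_J\le\omega$,
$$\int\sup_h\Big|\sum_{h(\hat J)\ge h}\chi_Jf_J\Big|^P\lesssim\omega^{P/2}|\{H\text{ minimal heavy}\}|+\sum_J\int\chi_J(X_J^*)^{P/2}.$$

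Sum over $H$ and $\omega$. The first terms are covered by (12). Each $J$ that occurs lies in $\Omega_{\omega/K^D}$, and at each point it occurs for at most $K$ balls $H$. So the second terms contribute $\lesssim K^{P-D\vartheta}\mathcal F\le K^{-1}\mathcal F$. ∎

The next lemma says that a ball where $X$ is large almost always has a descendant where $X$ became large very early.

**Lemma 13.** Given $\eta>0$, there are arbitrarily large $K$, and corresponding $\Gamma$, for which the following family is $\eta$-small. It consists of the pairs $(x,I)$ such that, for some $k\le N$, we have $X_{I,k}>\lambda$ and
$$X^*_{\tau,\max(k,k_\tau)}\le\lambda/\Gamma\quad\text{for all }\tau\in\Omega_{\omega/K},\ \tau\subset I.\tag{13}$$
Here $k_\tau=N-2d(h(\tau)-h(I))$.

*Proof.* Take $K=K_0K_1$, where $K_1$ is a large fixed power of $K_0$. We will let $K_0\to\infty$. Put
$$\Lambda=\lceil\log^3K\rceil,\qquad\alpha_0=\frac{\sqrt\lambda}{8K_0^D},\qquad\alpha=\frac{\alpha_0}\Lambda,\qquad\beta=\frac\lambda\Gamma .$$

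*Step 1: many large pieces.* Discard the pairs for which any of the following holds.

- The error $e_I$ for $\mathcal S_{K_0}(I)$ has $\sup_k|e_I|_k>\sqrt\lambda/2$.
- Some $J\in\mathcal S_{K_0}(I)$ has $X_J^*>\lambda/(4n\Lambda)^2$.
- For some $J\in\mathcal S_{K_0}(I)$, the error $e_J$ for $\mathcal S_{K_1}(J)$, taken at level $\omega/K_0$, has $\sup_k|e_J|_k>\alpha_0$.

By Lemma 12 and (11), the discarded family is $O(K_0^{-1}+\Lambda^PK_0^{-\vartheta}+K_0^{DP}K_1^{-1})$-small. For each remaining pair, the triangle inequality gives at least $n\Lambda$ balls $J\in\mathcal S_{K_0}(I)$ with $|f_J|_k>2\alpha_0$. Each of them satisfies
$$\Big|\sum_{\tau\in\mathcal S_{K_1}(J)}f_\tau\Big|_k>\alpha_0.\tag{14}$$

*Step 2: localisation.* Fix $I$ and a coset $B$ of $G_{I,N-d}$ containing a remaining point. By (1), all the families $\mathcal S$ and the weights of their members are constant on $B$. Let $\tau$ run over the union of the $\mathcal S_{K_1}(J)$. These are at most $K^D$ proper subballs of $I$. So $G_{\tau,k_\tau}\subset G_{I,N-d}$ by (1), and
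$$Z_{\tau,j}=\beta+1_B\,1[X^*_{\tau,k_\tau}\le\beta]\,\big(X_{\tau,\min(j,k_\tau)}-X_{\tau,k_\tau}\big)$$
is a standard cone martingale over $\tau$. It is independent of $j\le h(\tau)$, and $Z_\tau^*\le\beta+1_BX_\tau^*$. At points of $B$ satisfying (13),
$$X_{\tau,j}\le Z_{\tau,j}\qquad(j\ge k).\tag{15}$$

Say that $\tau$ has *class* $M$ if $\omega/2M<w_\tau\le\omega/M$. Then $K\le M\le K^D$, the class has at most $2M$ members, and they lie in $\Omega_{\omega/M}$.

Let $a$ run over the numbers $2^{-i}\alpha^2$ in $[\alpha^2K^{-2D},\alpha^2]$. Let $Z^{M,a}$ be the sum, over class $M$, of the martingales $Z_\tau$, each stopped at its passage time over $a$. We claim that, for $\Gamma$ large, the remaining points of $B$ have measure
$$\lesssim K_0^{nD}\sum_{M,a}(\sqrt a/\alpha)^n\,\big|\{(Z^{M,a})^*>\alpha\sqrt a/4\}\big|.\tag{16}$$

Suppose first that some class has $\sum X_{\tau,k}>\alpha^2$. By (15), the point lies in the set in (16) with $a=\alpha^2$.

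Otherwise, split the sum in (14) as follows.

- The $\tau$ of one class with $h(\tau)<k$ contribute at most $\alpha$, by (2).
- Those with $h(\tau)\ge k$ and $|f_\tau|\le\alpha K^{-D}$ contribute at most $\alpha$ in total.
- The other $\tau$ have $h(\tau)\ge k$ and $|f_\tau|\le\alpha$. Group them by class $M$ and by the condition $a/2<|f_\tau|^2\le a$.

There are fewer than $\Lambda$ parts, so some group $(M,a)$ contributes more than $\alpha$. Among $n\Lambda$ balls $J$, at least $n$ share the same $(M,a)$. For each of the at most $K_0^{nD}$ choices of these $n$ balls, apply Lemma 8 with the stopped martingales and
$$g_\tau=f_\tau\,1[a/2<|f_\tau|^2\le\min(a,Z_{\tau,h(\tau)})].$$
By (15), the point lies in the corresponding set $U$. This proves (16).

*Step 3: summation.* Take $\Gamma$ large in terms of $K$, and apply Proposition 11 with $2\beta$ in place of $\beta$. Where a stopped $Z_\tau$ exceeds $2\beta$, its maximum is $\lesssim1_B\min(X_\tau^*,a)$. So the summand in (16) is
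$$\lesssim\alpha^{-P}M^{P-p_n+\varepsilon}\sum_{\tau\text{ of class }M}\int_Ba^{P/2-r}\min(X_\tau^*,a)^r .$$
Each $a$ is a fixed multiple of $\lambda$. Since $r>P/2$,
$$\int_0^\infty a^{P/2-r}\min(y,a)^r\,\frac{da}a\lesssim y^{P/2}.$$
Integrate in $\lambda$, and sum over $B$, $I$ and $\omega$. The remaining family has size
$$\lesssim K_0^{D(n+P)}\Lambda^{P+1}\max_{M\ge K}M^{P-p_n+\varepsilon-\vartheta}\,\mathcal F .$$
By (10), the exponent of $M$ is negative for small $\varepsilon$. If $K_1$ is a sufficiently large power of $K_0$, all the coefficients of $\mathcal F$ tend to zero. ∎

**End of the proof.** Put $m=2d+1$. Apply Lemma 13 $m$ times, obtaining parameters $(K_i,\Gamma_i)$. At step $i$ use the tolerance $\eta(\Gamma_1\cdots\Gamma_{i-1})^{-P/2}$, and take $K_1^{-\vartheta}\le\eta$. Put
$$\omega_i=\omega/(K_1\cdots K_i),\qquad\lambda_i=\lambda/(\Gamma_1\cdots\Gamma_i).$$

Outside an $m\eta$-small family, each pair with $|f_I|^2>\lambda$ has balls $I=I_0\supset\dots\supset I_m$ and times $k_1\le\dots\le k_m\le N$ with
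$$I_i\in\Omega_{\omega_i},\qquad X_{I_i,k_i}>\lambda_i,\qquad N-k_i\le2d\,(h(I_i)-h(I_{i-1})).$$
Let $\tau=I_m$, and let $k\ge k_m$ be the passage time of $X_\tau$ over $\lambda_m$. Then $k\ge h(\tau)$. Averaging the last inequality over $2\le i\le m$ gives
$$N-k\le h(\tau)-h(I_1).\tag{17}$$
By (11), after discarding an $O(\eta)$-small family we have $|f_{I_1}|\le\sqrt\lambda/2$. Hence
$$|f_I-f_{I_1}|>\sqrt\lambda/2.\tag{18}$$
In particular $I\neq I_1$, so $w_I>\omega/K_1$. By (12), for any fixed $R$ the pairs with $\lambda\le R\omega$ have size $O(\int S^p)$. So assume $\lambda>R\omega$.

Fix $\tau$, $k$ and $t_0\in\tau$. Let $\phi$ be the indicator of the event that $\tau\in\Omega_{\omega_m}$ and $X_\tau$ has passage time $k$ over $\lambda_m$. It is $G_{\hat\tau,k}$-invariant. Let $J$ run over the balls with
$$t_0\in\hat J\setminus J,\qquad h(J)\le h(\tau)-(N-k),$$
and put $\chi_J=1[w_{\hat J}\le\omega]$.

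The group $\{c(z-t_0):|c|\le q^{N+h(\hat J)}\}$ lies in $G_{\hat\tau,k}\cap G_{\hat J,N}$. By Lemma 4,
$$\sum_J\int\phi\chi_J|f_J|^2=\sum_J\int\phi\chi_Jw_J\le\omega\int\phi .$$
The functions $\phi\chi_Je(-x_1t_0)f_J$ are orthogonal by (2), and they are martingale differences indexed by $h(\hat J)$. By (17), $f_I-f_{I_1}$ is, up to a unimodular factor, a difference of two of their partial sums. By Doob's inequality, the points where (18) occurs with this $\tau$ and $k$ have measure $\lesssim R^{-1}\int\phi$.

Sum over $\tau$ and $k$. The remaining family has size $\lesssim R^{-1}(\Gamma_1\cdots\Gamma_m)^{P/2}\mathcal F$. Choosing $R$ large shows that $\{|f_I|^2>\lambda\}$ is $O(\eta)$-small. This proves Theorem 2 and closes the induction. ∎

## 5. Consequences and sharpness

**Upper bounds in Theorem 1.** The group $T_\theta$ lies in the ball of radius $\delta^{-n}$ about $0$, so $1_BE_\theta g$ is adapted to $\theta$. Part (a) is Theorem 2 with $P=p$, or orthogonality if $p=2$.

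At $p_n$, put $f^a=\sum_\theta f_\theta1[a<|f_\theta|\le2a]$ for dyadic $a$, and let $S_a$ be its square function. Pointwise,
$$|f|^{p_n}\lesssim S^{p_n}+(N+1)^{p_n}\sum_a|f^a|^{p_n}.$$
Since $|f^a|\le2a/\delta$, Theorem 2 at exponent $p_n-\varepsilon$ gives $\int|f^a|^{p_n}\lesssim\delta^{-\varepsilon}\int S_a^{p_n}$. Sum over $a$.

**Lower bounds in Theorem 1.** Take $g=1$ and $B\ni0$. We keep the identification of $x$ with $u$, and note that $|T_I|=q^{(p_n-1)h(I)}$.

Call $I$ *root-free* if no root of $u$ in $\overline{\mathbb K}$ is within distance $q^{-h(I)}$ of $I$. If $u\ne0$, at most $d$ balls of each depth fail to be root-free. On a root-free ball, $\|u-u(t)\|_I<|u(t)|$. So $t\mapsto x\cdot\gamma(t)$ is a similarity of $I$ onto a ball of radius $q^{-h(I)}\|u\|_I$. Hence
$$E_I1(x)=0\quad\text{if }I\text{ is root-free and }x\notin T_I.\tag{19}$$

For $I\ni t_0$ of depth $h\le N$, consider the polynomials $u=\sum c_j(z-t_0)^j$ with $|c_d|=q^{nh}$ and $|c_j|<q^{(j+1)h}$ for $j<d$. They form a subset of $T_I\cap B$ of measure $\gtrsim|T_I|$. Their roots are at distance less than $q^{-h}$ from $t_0$, so these sets are disjoint for different $I$. On each of them, (19) applies to every $J$ with $t_0\in\hat J\setminus J$ and $h(J)\le h$. This gives $|E_{\mathfrak o}1|=|E_I1|=q^{-h}$. Summing over $I$,
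$$\int_B|E_{\mathfrak o}1|^{p_n}\gtrsim N .$$

For the square function, put $\nu=\sum_\theta1_{T_\theta}$. Then (19) gives
$$S^2\le\delta^2\nu+d\max_\theta|E_\theta1|^2,\qquad|E_\theta1|\lesssim\max_{I\subset\theta}q^{-h(I)}1_{T_I}.$$
The second bound is trivial if $x\in T_\theta$. Otherwise, apply (19) at the last depth at which no $T_I$ with $I\subset\theta$ contains $x$.

For $h(I)\ge N$, the constraint on the leading coefficient gives $|T_I\cap B|\le q^{-n(h(I)-N)}|T_I|$. Therefore $\sum_\theta\int_B|E_\theta1|^{p_n}\lesssim1$.

If $\nu\ge nq^j$ and $u\neq0$, some root-free $I$ of depth $N-j$ contains a $\theta$ with $x\in T_\theta$. Then $x\in G_{I,N}$. Hence
$$|\{\nu\ge nq^j\}|\le q^{Np_n-jp_d},\qquad\text{and also}\qquad|\{\nu\ge1\}|\le q^{Np_n}.$$
We have $p_n/2<p_d$ for $n\ge3$, with equality for $n=2$. So $\int_BS^{p_n}$ is $O(1)$ for $n\ge3$ and $O(N)$ for $n=2$. This proves (b).

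For $p>p_n$, the bound $S\le\delta^{1/2}$ gives $\int_BS^p\lesssim N\delta^{(p-p_n)/2}$, while $\int_B|E_{\mathfrak o}1|^p\ge1$. This proves (c). ∎

**Proof of Corollary 3.** The case $P=2$ is orthogonality. Otherwise choose $2<p<P_0<P<P_1$ with $p+P_1<2p_n$.

Let $\Pi_\theta$ be the projection onto functions adapted to $\theta$. It is a twisted average over $T_\theta$, so it is a contraction on every $L^s$. Put $A_s=\ell^2(L^s)$. By Theorem 2, for $i=0,1$,
$$\Big\|\sum\Pi_\theta F_\theta\Big\|_{P_i}\lesssim\|F\|_{A_p}^{p/P_i}\|F\|_{A_\infty}^{1-p/P_i}.$$
By reiteration, this operator maps $(A_p,A_\infty)_{1-p/P,\,P}$ to $L^P$. The $K$-functional of $F$ is at most a constant times the $\ell^2$ sum of those of the $F_\theta$. So $A_P$ embeds in this space, by Minkowski's inequality. This proves decoupling.

For the exponential sum, take $\mathbb K=\mathbb Q_q$ with $q>n$ prime, and its standard character. Take $N$ so large that the support of $a$ injects into $\mathbb Z/q^N\mathbb Z$. Apply decoupling to the functions $a_me(x\cdot\gamma(m))1_B$ with $B=q^{-nN}\mathbb Z_q^n$. This gives the stated inequality with the integral replaced by the average over the grid $q^{-nN}\mathbb Z^n/\mathbb Z^n$. Let $N\to\infty$. The counting statement is the case $a=1_A$, $P=2s$. ∎
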